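\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\W}{{\bf W}}
\newcommand{\n}{{\bf n}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\allowdisplaybreaks

\begin{document}

\title[Weak Willmore flow]{Global weak solutions to the Willmore flow of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Willmore flow, weak solutions, concentration-cancellation, partial regularity}

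\begin{abstract}
We prove that every closed immersed surface in $\R^n$, of any genus and any energy, is the initial value of a global weak solution to the Willmore flow. At almost every time the solution is a $W^{4,2}$ surface with finitely many punctures, and the equation holds across the punctures. Apart from finitely many times, it is smooth near every point at which a tangent cone contains no multiple plane. We approximate the flow by penalizing the concentration of curvature. The limit is identified by a concentration-cancellation argument for the bending stress, adapted from the theory of planar liquid crystal flows.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the Willmore flow of a closed surface $\Sigma$ in $\R^n$, $n\ge3$:
\begin{equation}\label{eqn:WF}
\pa_tf=-\W(f),\qquad \W(f)=\Delta H+\langle A^\circ_{ij},H\rangle A^\circ_{ij},
\end{equation}
with the initial condition
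\begin{equation}\label{eqn:IC}
f|_{t=0}=f_0.
\end{equation}
Here $f(\cdot,t):\Sigma\to\R^n$ is an immersion, $A$ is its second fundamental form, $A^\circ$ is the trace-free part of $A$, and $H=A_{ii}$. Repeated indices are summed over an orthonormal tangent frame $e_1,e_2$. The operators $\nabla$ and $\Delta$ use the normal connection, and $D$ is the derivative in $\R^n$. With $da$ the area element, set
\begin{equation}\label{eqn:GB}
\cW(f)=\frac14\int_\Sigma|H|^2da,\qquad
\cE(f)=\frac12\int_\Sigma|A|^2da=2\cW(f)-2\pi\chi(\Sigma).
\end{equation}
Then $\cW\le\cE$, and $\W$ is the $L^2$ gradient of $\cE$.

A smooth solution can break down only through concentration of $|A|^2da$ \cite{KS02}. We therefore approximate \eqref{eqn:WF} by penalizing concentration at a scale $\ve>0$. Let $\delta=\delta(n)>0$ be the constant of Lemma \ref{lem:KS}. Fix $\eta\in C_c^\infty(B_2,[0,1])$ with $\eta=1$ on $B_1$. Fix a smooth nondecreasing $\Phi$ with $\Phi=0$ on $(-\infty,\delta]$ and $\Phi=1$ on $[2\delta,\infty)$. Put
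\[
m_f(y)=\int_\Sigma\eta\Big(\frac{f-y}{\ve}\Big)|A|^2da,\qquad
\cP_\ve(f)=\frac1{\ve^{n+1}}\int_{\R^n}\Phi(m_f(y))\,dy.
\]
If $\W_\ve$ denotes the $L^2$ gradient of $\cE_\ve=\cE+\cP_\ve$, the penalized flow is
\begin{equation}\label{eqn:PF}
\pa_tf=-\W_\ve(f).
\end{equation}

Classical solutions of \eqref{eqn:WF} are global when $f_0$ is close to a round sphere, by Simonett \cite{Simonett}, and when $\int|A^\circ|^2$ is small, by Kuwert--Sch\"atzle \cite{KS01}. In $\R^3$ the condition $\cW(f_0)\le8\pi$ suffices for spheres \cite{KS04} and for tori of revolution \cite{DMSS}. For larger energy, the computations of Mayer--Simonett \cite{MS} point to singularities in finite time, and Blatt \cite{Blatt} proved that singularities do form, in finite or infinite time.

This leads to the question whether the flow of an arbitrary surface can be continued for all time in a weak sense. Brakke \cite{Brakke} answered the corresponding question for mean curvature flow, and Struwe \cite{Struwe} for the harmonic map flow of surfaces. For the Willmore flow, Palmurella--Rivi\`ere \cite{PR1,PR2} developed a parametric theory. It treats weak immersions of small energy, and it bounds the existence time of smooth data from below by quantities defined in the energy class. Brazda--Kru\v z\'ik--Stefanelli \cite{BKS} constructed generalized minimizing movements of varifolds for bending energies. They use the Wasserstein distance, which gives a different evolution. We know of no earlier construction of a global solution to \eqref{eqn:WF} for general initial surfaces.

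Our method comes from the Ericksen--Leslie system in the plane. Du--Wang \cite{DW}, following Du--Huang--Wang \cite{DHW}, Kortum \cite{Kortum} and DiPerna--Majda \cite{DM}, pass to the limit in a penalized system one time slice at a time. When the dissipation of a slice is bounded, compactness fails at only finitely many points. A Pohozaev argument with linear vector fields then shows that the energy lost there exerts no stress. We apply this idea to the bending stress. Since \eqref{eqn:WF} has order four, a point can also carry a force, and this must be excluded as well. The penalty $\cP_\ve$ is designed for both purposes: it vanishes away from the concentration points, and it is invariant under translations.

We need some notation. Write $\mu_f=f_\#(da)$. Measures converge in duality with $C_c(\R^n)$, and integral varifolds are identified with their weight measures. Closed surfaces may be disconnected, nonorientable or empty.

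A finite measure $\mu$ on $\R^n$ is a \emph{punctured surface} if the following hold:
\begin{itemize}
\item $\mu(B_r(x))\le Cr^2$ for all $x$ and $r$;
\item every point outside a finite set of \emph{punctures} has a neighborhood $U$ in which $\mu$ is a finite sum of area measures of $W^{4,2}$ graphs with no boundary in $U$;
\item $A$ and $\W$, computed on these graphs, belong to $L^2(\mu)$.
\end{itemize}
Weak derivatives of two Sobolev functions agree almost everywhere on the set where the functions agree. Hence the tangent plane, $A$ and $\W$ are determined $\mu$-a.e.\ by $\mu$ alone, and so is $\cE(\mu)=\frac12\int|A|^2d\mu$. The \emph{bending stress} is
\[
\mathbb T=H\otimes H+\Big(\frac12|H|^2\delta_{ij}-2\langle H,A_{ij}\rangle\Big)e_i\otimes e_j.
\]
For $X\in C_c^\infty(\R^n,\R^n)$ put
\[
L_\mu(X)=\int\big(\mathbb T:DX+\langle H,D^2X(e_i,e_i)\rangle\big)d\mu.
\]
On a smooth closed surface this is the first variation of $\cE$ along $X$ (see Appendix \ref{app}).

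\begin{definition}\label{def:weak}
A \emph{global weak solution} to \eqref{eqn:WF}, \eqref{eqn:IC} is a family $(\mu_t)_{t\ge0}$ of integral $2$-varifolds, with finite mass and mean curvature in $L^2(\mu_t)$, such that $\mu_0=\mu_{f_0}$ and the following hold. Measurability in time of the integrands is part of the definition.
\begin{enumerate}
\item For a.e.\ $t$, $\mu_t$ is a punctured surface and
\begin{equation}\label{eqn:balance}
\int\langle\W,X\rangle\,d\mu_t=L_{\mu_t}(X)\qquad\text{for all }X\in C_c^\infty(\R^n,\R^n).
\end{equation}
\item The velocity is $-\W$. That is, there is $b\in L^2(0,\infty)$ such that for all $0\le s<t$ and $\phi\in C_c^1(\R^n)$,
\begin{equation}\label{eqn:velocity}
\Big|\mu_t(\phi)-\mu_s(\phi)+\int_s^t\!\!\int\langle D\phi,\W\rangle\,d\mu_\tau d\tau\Big|
\le\|\phi\|_{L^\infty}\int_s^tb\,d\tau.
\end{equation}
\item With $\cD(t)=\int_0^t\int|\W|^2d\mu_\tau d\tau$, we have
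\[
\cW(\mu_t)+\tfrac12\cD(t)\le\cW(f_0)\ \text{ for all }t,\qquad
\cE(\mu_t)+\cD(t)\le\cE(f_0)\ \text{ for a.e. }t.
\]
\end{enumerate}
\end{definition}

Condition (2) is the $L^2$-flow condition of Mugnai--R\"oger \cite{MR}, strengthened so that $\mu_t(\phi)$ is absolutely continuous. In particular no part of the surface can vanish suddenly. For a smooth family of embeddings, (2) is equivalent to $(\pa_tf)^\perp=-\W$ on compact time intervals, because the normal derivative of $\phi$ can be prescribed while $\|\phi\|_{L^\infty}$ stays arbitrarily small. In (1) the support of $X$ may contain punctures. This rules out, for example, a surface pinned at a point.

Let $\mu$ be an integral $2$-varifold with $H\in L^2(\mu)$. By the monotonicity formula \cite{Simon}, \cite[Appendix A]{KS04}, its blow-ups at any point $x$ subconverge to cones. We call $x$ a \emph{simple point} of $\mu$ if one such cone $\bC$ satisfies
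\begin{equation}\label{eqn:simple}
\bC(P\cap B_1)<2\pi\qquad\text{for every $2$-plane $P$ through }0.
\end{equation}
Points of density less than two are simple. So are points where several $C^1$ sheets meet with distinct tangent planes.

\begin{assumption}\label{assum}
$\Sigma$ is a closed surface and $f_0\in W^{2,2}\cap W^{1,\infty}(\Sigma,\R^n)$. For some smooth metric on $\Sigma$ and some $c>0$, we have $|df_0(v)|\ge c|v|$ for all tangent vectors $v$ at almost every point.
\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumption \ref{assum}, problem \eqref{eqn:WF}, \eqref{eqn:IC} has a global weak solution with the following properties.
\begin{itemize}
\item[(a)] For a.e.\ $t$, $\mu_t$ has at most $C(n)\cE(f_0)$ punctures.
\item[(b)] There is a set $\mathcal T$ of at most $C(n)\cE(f_0)$ times with the following property. If $t_0\in(0,\infty)\setminus\mathcal T$ and $x_0$ is a simple point of $\mu_{t_0}$, then near $(x_0,t_0)$ the family $\mu_t$ is a finite sum of area measures of smooth embedded solutions to \eqref{eqn:WF}.
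\item[(c)] If $f_0$ is smooth, then $\mu_t$ is the area measure of the classical solution for as long as that solution exists.
\item[(d)] If $\cW(f_0)<8\pi$, then for all $t\in(0,\infty)\setminus\mathcal T$ the varifold $\mu_t$ is a smooth closed embedded surface, possibly empty, and \eqref{eqn:WF} holds classically near each of its points.
\end{itemize}
\end{theorem}

We do not prove uniqueness, or monotonicity of the energy between two positive times. Near points that are not simple we obtain only Definition \ref{def:weak} and (a). In particular, we do not identify the remainder in \eqref{eqn:velocity} with $\iint\phi\langle H,\W\rangle$ there. If several sheets meet at a puncture, \eqref{eqn:balance} controls only the sum of the forces on them.

Section \ref{sec:est} shows that \eqref{eqn:PF} is globally solvable and collects bounds independent of $\ve$. Section \ref{sec:conv} contains the concentration-cancellation argument and the limit $\ve\to0$. In Section \ref{sec:reg} we remove bubbles at simple points and prove Theorem \ref{thm:main}. The variation formulas are computed in Appendix \ref{app}.

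\section{Uniform estimates on penalized solutions}\label{sec:est}
Write $\|\cdot\|_p$ for the norm of $L^p(\Sigma,da)$. Simon's monotonicity formula \cite[Section 1]{Simon} gives, for every smooth closed immersed surface and all $x\in\R^n$, $r>0$,
\begin{equation}\label{eqn:Simon}
\frac{\mu_f(B_r(x))}{r^2}+\int_\Sigma\frac{|(f-x)^\perp|^2}{|f-x|^4}\,da\le C\,\cW(f).
\end{equation}
We also use two local estimates of Kuwert--Sch\"atzle. Part (i) below is \cite[Proposition 2.6 and Theorem 2.10]{KS01}. Part (ii) is their interior estimate \cite[Theorem 3.5]{KS01}, whose proof uses the equation only on the support of cutoff functions in $B_r(x)$.

\begin{lemma}\label{lem:KS}
There is $\delta=\delta(n)>0$ such that the following hold for smooth immersions of closed surfaces, with $\Sigma_r=f^{-1}(B_r(x))$.
\begin{itemize}
\item[(i)] If $\int_{\Sigma_r}|A|^2da\le3\delta$, then
\[
\sup_{\Sigma_{r/2}}|A|^4+\int_{\Sigma_{r/2}}|\nabla^2A|^2da\le C(n)\int_{\Sigma_r}\big(|\W|^2+r^{-4}|A|^2\big)da.
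\]
\item[(ii)] Suppose that for $|t-t_0|<\tau$ a smooth family of immersions satisfies \eqref{eqn:WF} on $\Sigma_r$ and $\int_{\Sigma_r}|A|^2da\le3\delta$. Then $|\nabla^mA|\le C(n,m,r,\tau)$ on $\Sigma_{r/2}$ for $|t-t_0|<\tau/2$ and all $m\ge0$.
\end{itemize}
\end{lemma}

By Appendix \ref{app},
\begin{equation}\label{eqn:grad}
\W_\ve=(1+w)\W+2\nabla_iw\,\nabla_iH+(\nabla_i\nabla_jw)A_{ij}+\tfrac12|A|^2(Dw)^\perp,
\end{equation}
where the weight
\begin{equation}\label{eqn:w}
w(x)=w_f(x)=\frac2{\ve^{n+1}}\int_{\R^n}\Phi'(m_f(y))\,\eta\Big(\frac{x-y}\ve\Big)dy
\end{equation}
is evaluated along $f$. For every $f$ we have $w\ge0$ and $|D^lw|\le C_l\ve^{-1-l}$. Moreover,
\begin{equation}\label{eqn:off}
w(x)=0\quad\text{whenever}\quad\int_{f^{-1}(B_{4\ve}(x))}|A|^2da\le\delta.
\end{equation}

\begin{proposition}\label{prop:global}
For every $\Lambda$ there is $\ve_\Lambda>0$ with the following property. If $\ve<\ve_\Lambda$ and $f^0$ is a smooth closed immersed surface with $\cE_\ve(f^0)\le\Lambda$, then \eqref{eqn:PF} has a smooth solution on $[0,\infty)$ starting from $f^0$. Its velocity $V=\pa_tf$ satisfies
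\begin{equation}\label{eqn:EI}
\cE_\ve(f(t))+\int_0^t\|V\|_2^2\,ds=\cE_\ve(f^0).
\end{equation}
\end{proposition}

\begin{proof}
Write $f=f^0+u$ with $u$ normal along $f^0$. The equation $(\pa_tf)^\perp=-\W_\ve$ becomes a quasilinear parabolic system for $u$ with principal part $(1+w)g^{ij}g^{kl}\pa_{ijkl}u$, where $g$ is the induced metric. Its only nonlocal ingredient is $w_f$, which depends smoothly on $u\in C^2$ with values in every $C^l(\R^n)$. This dependence is of lower order. The usual contraction argument in parabolic H\"older spaces, followed by Schauder estimates, therefore gives a smooth solution for a short time. A reparametrization makes the velocity normal, and \eqref{eqn:EI} holds as long as the solution exists.

Suppose that the maximal time $T$ is finite. In Steps 1--3, constants $C$ may depend on $\ve$, $\Lambda$ and $f^0$, but not on $t<T$.

First we choose $\ve_\Lambda$. We have $|Dm_f|\le C(\eta)\Lambda/\ve$. If $m_f(y)\ge3\delta$ for some $y$, then $m_f\ge2\delta$ on a ball of radius $c(\Lambda)\ve$, so $\cP_\ve(f)\ge c(\Lambda)/\ve$. For $\ve<\ve_\Lambda$ this contradicts \eqref{eqn:EI}. Hence
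\begin{equation}\label{eqn:nonconc}
\int_{f^{-1}(B_\ve(y))}|A|^2da<3\delta\qquad\text{for all }y\in\R^n,\ t<T.
\end{equation}

\emph{Step 1: an integral bound for $\|A\|_\infty$.}
Apply Lemma \ref{lem:KS}(i) on a family of balls of radius $\ve$ with bounded overlap whose halves cover $\R^n$. By \eqref{eqn:nonconc},
\[
\|A\|_\infty^4+\|\nabla^2A\|_2^2\le C(1+\|\W\|_2^2).
\]
Since $\|A\|_2\le C$, it follows that $\|\nabla A\|_2^2+\|A\|_4^4\le C(1+\|\W\|_2)$. On the other hand, \eqref{eqn:grad} and $w\ge0$ give
\[
|\W|\le|V|+C(|\nabla A|+|A|^2+|A|).
\]
Thus $\|\W\|_2^2\le C(1+\|V\|_2^2)$, and by \eqref{eqn:EI},
\begin{equation}\label{eqn:L4}
\int_0^T\|A\|_\infty^4\,dt<\infty.
\end{equation}

\emph{Step 2: higher derivatives.}
Fix $t_0<T$ and let $K=K(t_0)=1+\sup_{t\le t_0}\|A(t)\|_\infty$. We claim that
\begin{equation}\label{eqn:high}
\|\nabla^mA(t)\|_\infty\le C_mK^{m+1}\qquad\text{for }t\le t_0,\ m\ge0.
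\end{equation}
Consider contractions of the form
\[
c*\nabla^{i_1}A*\dots*\nabla^{i_r}A,\qquad k=i_1+\dots+i_r,
\]
where $c$ is a constant or a derivative $D^lw$, $l\ge0$, evaluated on tangent and normal vectors. Call $k+r$ the weight of such a term. A covariant derivative raises the weight by at most one and does not lower $r$. By \eqref{eqn:grad}, $V+(1+w)\Delta H$ is a sum of terms with $r\ge1$, $k\le1$ and weight at most $3$.

For any normal velocity one has \cite[Section 2]{KS02}
\[
\pa_t^\perp\nabla^mA=\nabla^{m+2}V+\sum_{i+j+l=m}\nabla^iA*\nabla^jA*\nabla^lV.
\]
By Simons' identity and commutation of derivatives, $\pa_t^\perp\nabla^mA+(1+w)\Delta^2\nabla^mA$ is therefore a sum of terms with $r\ge1$, $k\le m+3$ and weight at most $m+5$. Multiply by $\nabla^mA$ and integrate. Integrate by parts twice in the principal term, and once in any term containing $\nabla^{m+3}A$. With $y_j=\|\nabla^jA\|_2$, and using $w\ge0$, we obtain
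\begin{equation}\label{eqn:ym}
\frac d{dt}y_m^2+2y_{m+2}^2\le C\sum\int_\Sigma|\nabla^{i_1}A|\cdots|\nabla^{i_r}A|\,da.
\end{equation}
The sum is finite, and each of its terms has
\[
r\ge2,\qquad i_j\le m+2,\qquad k\le2m+3,\qquad k+r\le2m+6.
\]
This includes the terms from the variation of the metric, and those from replacing $\|\Delta\nabla^mA\|_2^2$ by $y_{m+2}^2$.

Hamilton's interpolation inequalities \cite[Section 12]{Hamilton} state that, for $0\le i\le l$ and $l\ge1$,
\begin{equation}\label{eqn:Ham}
\|\nabla^iA\|_{2l/i}\le CK^{1-i/l}y_l^{i/l},\qquad y_i\le Cy_0^{1-i/l}y_l^{i/l},
\end{equation}
with constants independent of the metric. They bound each integral in \eqref{eqn:ym} by $CK^{r-2}y_py_q$ for some $p,q\le m+2$ with $p+q=k$. To see this, let $i_1$ be the largest index.
\begin{itemize}
\item If $i_1\ge k/2$, take $p=i_1$. Put the first factor in $L^2$ and the others in $L^{2q/i_j}$. When $q=0$, put one of the others in $L^2$ and the rest in $L^\infty$.
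\item If $i_1<k/2$, take $q=\lfloor k/2\rfloor$ and put the $j$th factor in $L^{k/i_j}$. For $1\le i\le q$, the Cauchy--Schwarz inequality and \eqref{eqn:Ham} give $\int|\nabla^iA|^{k/i}\le CK^{k/i-2}y_py_q$.
\end{itemize}
Since $y_0\le C$, $K\ge1$ and $r-2\le2m+4-k$, we have
\[
K^{r-2}y_py_q\le CK^{2m+4-k}\,y_{m+2}^{k/(m+2)}.
\]
Here $k/(m+2)<2$. The term $K^4y_m^2$ obeys the same bound with $k=2m$. Young's inequality now yields
\[
\frac d{dt}y_m^2+K^4y_m^2\le C_mK^{2m+4},
\]
so $y_m\le C_mK^m$ on $[0,t_0]$. The Michael--Simon inequality implies
\[
\|\psi\|_\infty^4\le C\|\psi\|_2^2\big(\|\nabla^2\psi\|_2^2+K^4\|\psi\|_2^2\big)
\]
for normal-valued tensors $\psi$ \cite[Lemma 2.8]{KS01}. Taking $\psi=\nabla^mA$ proves \eqref{eqn:high}.

\emph{Step 3: continuation.}
By \eqref{eqn:high}, $|\pa_t|A|^2|\le CK(t_0)^6$ on $[0,t_0]$. Suppose that $K$ is unbounded. Choose $t_j\uparrow T$ with $K_j=K(t_j)=1+\|A(t_j)\|_\infty\to\infty$. Then $\|A\|_\infty\ge K_j/2$ on $[t_j-cK_j^{-4},t_j]$. The integral of $\|A\|_\infty^4$ over these shrinking intervals is at least $c/16$, contrary to \eqref{eqn:L4}.

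Hence all $\nabla^mA$ and $\nabla^mV$ are bounded on $[0,T)$. As in \cite{KS02}, the metrics stay uniformly equivalent and $f(t)$ converges smoothly to an immersion as $t\uparrow T$. The solution then extends beyond $T$, a contradiction.
\end{proof}

For a fixed smooth $f^0$, \eqref{eqn:Simon} gives $m_{f^0}\le C(f^0)\ve^2$. Hence $\cP_\ve(f^0)=0$ for small $\ve$. In that case \eqref{eqn:EI} and \eqref{eqn:GB} imply
\begin{equation}\label{eqn:unif}
\begin{split}
\cE(f(t))+\int_0^t\|V\|_2^2\,ds&\le\cE(f^0),\\
\cW(f(t))+\frac12\int_0^t\|V\|_2^2\,ds&\le\cW(f^0).
\end{split}
\end{equation}
For $\phi\in C^1(\R^n)$ we also have
\begin{equation}\label{eqn:transport}
\frac d{dt}\mu_{f(t)}(\phi)=\int_\Sigma\langle D\phi-\phi H,V\rangle\,da.
\end{equation}
Take first $\phi=1$ and then a general $\phi$. For $s,t\le T$ we get
\begin{equation}\label{eqn:holder}
\begin{split}
\mu_{f(t)}(\R^n)&\le\mu_{f^0}(\R^n)+2\Lambda\sqrt t,\\
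|\mu_{f(t)}(\phi)-\mu_{f(s)}(\phi)|&\le C\|\phi\|_{C^1}|t-s|^{1/2}.
\end{split}
\end{equation}
Here $C$ depends only on $\Lambda$, $T$ and a bound for the initial area.

\section{Convergence of the penalized approximation}\label{sec:conv}
We first work at a fixed time. Let $\ve_k\to0$, and let $f_k:\Sigma_k\to\R^n$ be smooth closed immersed surfaces. Put $V_k=-\W_{\ve_k}(f_k)$ and $\mu_k=\mu_{f_k}$. Assume that
\begin{equation}\label{eqn:slice}
\cE(f_k)\le\Lambda_1,\qquad \mu_k(\R^n)+\|V_k\|_2\le\Lambda_2,\qquad\mu_k\to\mu.
\end{equation}

We recall the local graph representation of Langer \cite{Langer}. Suppose that $|A|\le K$ on $f^{-1}(B_\rho(x))$, and let $r\le c(n)\min\{\rho,1/K\}$. Every $p\in f^{-1}(B_{2r}(x))$ has a neighborhood on which $f$ is a graph of small slope over the disc of radius $5r$ in the tangent plane at $p$. The function $|f-x|^2$ is convex in the graph coordinates and exceeds $4r^2$ at the boundary. So the part of this graph in $B_{2r}(x)$ is exactly one component of $f^{-1}(B_{2r}(x))$. A component that reaches $B_r(x)$ has area at least $cr^2$, and by \eqref{eqn:Simon} there are at most $C\cW(f)$ of these. In $B_r(x)$, the measure $\mu_f$ is the sum of the area measures of the corresponding graphs.

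\begin{lemma}\label{lem:compact}
Under \eqref{eqn:slice}, $\mu$ is a punctured surface with at most $2\Lambda_1/\delta$ punctures. Moreover,
\begin{equation}\label{eqn:lsc}
\cE(\mu)\le\liminf_{k\to\infty}\cE(f_k),\qquad\int|\W|^2d\mu\le\liminf_{k\to\infty}\|V_k\|_2^2,
\end{equation}
and for every $X\in C_c(\R^n,\R^n)$,
\begin{equation}\label{eqn:Vconv}
\int_{\Sigma_k}\langle V_k,X\circ f_k\rangle\,da\to-\int\langle\W,X\rangle\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
The limit quantities depend only on $\mu$, so we may pass to subsequences. Assume that $(f_k)_\#(|A|^2da)\to\nu$, and set
\begin{equation}\label{eqn:S}
S=\{x\in\R^n:\nu(\{x\})\ge\delta\}.
\end{equation}
Then $\#S\le2\Lambda_1/\delta$.

Let $x\notin S$ and choose $\rho$ with $\nu(\overline B_{8\rho}(x))<\delta$. For large $k$, \eqref{eqn:off} shows that $w_{f_k}=0$ on $B_{4\rho}(x)$. Hence $\W(f_k)=-V_k$ there. Lemma \ref{lem:KS}(i) bounds $A$ in $L^\infty$ and $\nabla^2A$ in $L^2$ on $f_k^{-1}(B_{2\rho}(x))$. An integration by parts then bounds $\nabla A$ in $L^2$ on $f_k^{-1}(B_\rho(x))$.

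Consequently, in a smaller ball around $x$, $\mu_k$ is a sum of boundedly many graphs whose graph functions $u$ are bounded in $W^{4,2}$. Along a subsequence their number is constant and their base planes converge. The functions converge weakly in $W^{4,2}$ and strongly in $C^2$. On a graph,
\[
\W=a_1(Du)D^4u+a_2(Du,D^2u)D^3u+a_3(Du,D^2u)
\]
with smooth $a_i$. Thus on each sheet $A$ converges uniformly and $\W$ converges weakly in $L^2$.

The bound $\mu(B_r(x))\le Cr^2$ follows from \eqref{eqn:Simon}, and it gives $\mu(S)=0$. A partition of unity now proves \eqref{eqn:lsc}, and also \eqref{eqn:Vconv} when $X$ vanishes near $S$. The general case follows from
\[
\int_{f_k^{-1}(B_r(x))}|V_k|\,da+\int_{B_r(x)}|\W|\,d\mu\le Cr.\qedhere
\]
\end{proof}

The stress $\mathbb T$ is quadratic in $A$ and may concentrate on $S$. We also have no uniform bound on the force produced by the penalty. The next lemma shows that together they leave no defect in the limit.

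\begin{lemma}[Concentration-cancellation]\label{lem:cancel}
Under \eqref{eqn:slice},
\[
\int\langle\W,X\rangle\,d\mu=L_\mu(X)\qquad\text{for all }X\in C_c^\infty(\R^n,\R^n).
\]
\end{lemma}

\begin{proof}
Keep the subsequence and the set $S=\{x_1,\dots,x_N\}$ from \eqref{eqn:S}.

\emph{Step 1: fields that are constant near $S$.}
Suppose that $X$ equals a constant $X_i$ on each of the disjoint balls $B_{4\rho}(x_i)$. Let $f_k^s=f_k+sX\circ f_k$. By Appendix \ref{app},
\begin{equation}\label{eqn:inner}
-\int_{\Sigma_k}\langle V_k,X\circ f_k\rangle\,da
=L_{\mu_k}(X)+\frac1{\ve_k^{n+1}}\int_{\R^n}\Phi'(m_{f_k})\,\pa_sm_{f_k^s}\big|_{s=0}\,dy.
\end{equation}
We claim that the last integral vanishes for large $k$.

At distance more than $1$ from $\spt X$ we have $\pa_sm_{f_k^s}=0$. On any compact set disjoint from $S$ we have $m_{f_k}<\delta$ for large $k$, so $\Phi(m_{f_k})=\Phi'(m_{f_k})=0$ there. Only the balls $B_{2\rho}(x_i)$ can therefore contribute. On such a ball $m_{f_k^s}(y)=m_{f_k}(y-sX_i)$ for small $s$. Its contribution is
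\[
-\int_{B_{2\rho}(x_i)}\langle X_i,D(\Phi\circ m_{f_k})\rangle\,dy=0,
\]
because $\Phi\circ m_{f_k}$ vanishes near the boundary. This proves the claim.

The support of $DX$ is a compact set disjoint from $S$, and near it the sheets converge in $C^2$. Hence $L_{\mu_k}(X)\to L_\mu(X)$. With \eqref{eqn:Vconv} and \eqref{eqn:inner}, this proves the lemma for such $X$.

\emph{Step 2: general fields.}
For $X\in C_c^\infty(\R^n,\R^n)$ and small $r$, put
\[
Y_r(x)=\sum_{i=1}^N\eta\Big(\frac{x-x_i}r\Big)\big(X(x)-X(x_i)\big).
\]
To leading order these are the localized Pohozaev fields $DX(x_i)(x-x_i)$. Step 1 applies to $X-Y_r$. Also $|Y_r|\le Cr$, $|DY_r|\le C$ and $|D^2Y_r|\le C/r$. Let $U_r=\bigcup_iB_{2r}(x_i)$, so that $\mu(U_r)\le Cr^2$. Then
\[
\Big|\int\langle\W,Y_r\rangle\,d\mu\Big|+|L_\mu(Y_r)|
\le Cr^2+C\int_{U_r}|A|^2d\mu+C\Big(\int_{U_r}|H|^2d\mu\Big)^{1/2}.
\]
The right side tends to zero with $r$.
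\end{proof}

The link between translation invariance and the residue at a point singularity, which underlies Step 1, is familiar for Willmore surfaces; see \cite{KS04,Riviere,Bernard}.

We now let time vary. An \emph{initial sequence for $\mu_0$ with levels $(\alpha,\beta)$} is a sequence of smooth closed immersed surfaces $f_k^0$, with bounded areas, such that
\[
\mu_{f_k^0}\to\mu_0,\qquad\limsup_{k\to\infty}\cE(f_k^0)\le\alpha,\qquad\limsup_{k\to\infty}\cW(f_k^0)\le\beta.
\]
Given one, choose $\ve_k\to0$ so small that $\cP_{\ve_k}(f_k^0)=0$ and Proposition \ref{prop:global} applies. Let $f_k(t)$ be the resulting solutions of \eqref{eqn:PF}, with velocities $V_k(t)$.

\begin{proposition}\label{prop:limit}
Along a subsequence, $\mu_{f_k(t_k)}\to\mu_t$ whenever $t_k\to t\in[0,\infty)$. The family $(\mu_t)$ starts from $\mu_0$ and satisfies Definition \ref{def:weak}, with $\alpha,\beta$ in place of $\cE(f_0),\cW(f_0)$. For a.e.\ $t$ it has at most $2\alpha/\delta$ punctures. If $t_k\to t$, then
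\begin{equation}\label{eqn:levels}
\begin{split}
\limsup_{k\to\infty}\cE(f_k(t_k))&\le\alpha-\cD(t),\\
\limsup_{k\to\infty}\cW(f_k(t_k))&\le\beta-\tfrac12\cD(t).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
The convergence follows from \eqref{eqn:holder} and the Arzel\`a--Ascoli theorem. By Allard's compactness theorem \cite{Allard}, each $\mu_t$ is an integral varifold with $\cW(\mu_t)\le\liminf_k\cW(f_k(t))$.

Put $v_k(t)=\|V_k(t)\|_2$ and $\ell(t)=\liminf_kv_k(t)$. By \eqref{eqn:unif} and Fatou's lemma, $\ell\in L^2(0,\infty)$. If $\ell(t)<\infty$, then Lemmas \ref{lem:compact} and \ref{lem:cancel} apply along a subsequence that depends on $t$. They give condition (1), the bound on the number of punctures, and $\int|\W|^2d\mu_t\le\ell(t)^2$.

For $X\in C_c(\R^n,\R^n)$ define
\[
G_k(t)=\int_{\Sigma_k}\langle V_k(t),X\circ f_k(t)\rangle\,da,\qquad G(t)=-\int\langle\W,X\rangle\,d\mu_t.
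\]
The number $G(t)$ depends only on $\mu_t$, and not on the subsequence. By \eqref{eqn:Vconv}, for a.e.\ $t$ and every $M$,
\begin{equation}\label{eqn:point}
(G_k(t)-G(t))\,{\bf 1}_{\{v_k(t)\le M\}}\to0
\end{equation}
along the whole sequence. On $\{\ell<M\}$, the function $G$ is thus the upper limit of the measurable functions equal to $G_k$ on $\{v_k\le M\}$ and to $-\infty$ elsewhere. Hence $G$ is measurable. So is $\int|\W|^2d\mu_t$, which is the supremum of $-2G(t)-\int|X|^2d\mu_t$ over a countable set of fields $X$.

On $[0,T]$ we have $|G_k|\le Cv_k$ and $|G|\le C\ell$. The set $\{v_k>M\}$ has measure at most $C/M^2$. Dominated convergence in \eqref{eqn:point} therefore gives
\[
\limsup_{k\to\infty}\int_0^T|G_k-G|\,dt\le C\limsup_{k\to\infty}\int_{\{v_k>M\}}(v_k+\ell)\,dt\le\frac CM.
\]
So $G_k\to G$ in $L^1(0,T)$. Take $X=D\phi$ and integrate \eqref{eqn:transport} in time. The term containing $H$ is at most $C\|\phi\|_{L^\infty}v_k$. This yields \eqref{eqn:velocity}, with $b$ a multiple of a weak $L^2$ limit of $v_k$.

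Finally, if $t_k\to t$, Fatou's lemma gives $\liminf_k\int_0^{t_k}v_k^2\,ds\ge\cD(t)$. Together with \eqref{eqn:unif} this proves \eqref{eqn:levels}, and condition (3) follows by lower semicontinuity.
\end{proof}

\section{Removal of bubbles and partial regularity}\label{sec:reg}
The surfaces $f_k(t)$ may carry bubbles that are invisible in $\mu_t$ and that could grow again later. At a simple point such bubbles can be cut away. Cutting along a good curve and inserting a disc is an idea of Simon \cite{Simon}. Restarting after each fixed loss of energy follows Struwe \cite{Struwe}.

\begin{lemma}\label{lem:surgery}
Let $f_k$ be an initial sequence for $\mu$ with levels $(\alpha,\beta)$, and let $x_0$ be a simple point of $\mu$. Suppose that for some $r_k\to0$,
\[
\int_{f_k^{-1}(B_{r_k}(x_0))}|A|^2da\ge\delta.
\]
Then $\mu$ has an initial sequence with levels $(\alpha-\delta/2,\beta)$. The upper limit of its areas is no larger than that of the $f_k$.
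\end{lemma}

\begin{proof}
Take $x_0=0$. We pass to subsequences without relabeling.

\emph{Step 1: a good annulus.}
By \eqref{eqn:Simon}, the push-forwards of $(|A|^2+|f_k^\perp|^2|f_k|^{-4})\,da$ converge to a finite measure $\nu$. Let $s_j\to0$ be radii along which the blow-ups of $\mu$ converge to a cone $\bC$ satisfying \eqref{eqn:simple}. We have $\nu(\overline B_{2s_j}\setminus B_{s_j})\to0$. By a diagonal choice we may assume that $r_k<s_k$, and that $h_k=f_k/s_k$ satisfies $\mu_{h_k}\to\bC$ and
\begin{equation}\label{eqn:annulus}
\int_{\Omega_k}(|A|^2+|h_k^\perp|^2)\,da\le\theta_k^4,\qquad\Omega_k=\{1<|h_k|<2\},
\end{equation}
with $0<\theta_k\to0$. From now on all geometric quantities refer to $h_k$. The area of $\Omega_k$ is bounded, and $Z_k=\Omega_k\cap\{|h_k^\perp|>\theta_k\}$ has area at most $\theta_k^2$.

\emph{Step 2: a good level set.}
For a regular value $\rho\in(1,2)$ of $|h_k|$, let $\gamma_\rho=\{|h_k|=\rho\}$. Parametrize a component by arclength, with image curve $c$, unit tangent $\tau=c'$ and outer conormal $\n=h_k^\top/|h_k^\top|$. Differentiating $\langle c,\tau\rangle=0$ gives
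\begin{equation}\label{eqn:frenet}
c''=A(\tau,\tau)+\kappa\n,\qquad\n'=A(\tau,\n)-\kappa\tau,\qquad
\kappa=-\frac{1+\langle c,A(\tau,\tau)\rangle}{|h_k^\top|}.
\end{equation}
Since $|\nabla|h_k||=|h_k^\top|/|h_k|$, the coarea formula yields
\[
\int_1^2\!\!\int_{\gamma_\rho\cap Z_k}|c''|\,ds\,d\rho\le C\int_{Z_k}(1+|A|)\,da\to0.
\]
With \eqref{eqn:annulus}, we can therefore choose regular values $\rho_k\in(1,2)$ such that
\[
\operatorname{length}(\gamma_{\rho_k})\le C,\qquad\int_{\gamma_{\rho_k}}|A|^2ds\to0,\qquad\int_{\gamma_{\rho_k}\cap Z_k}|c''|\,ds<2\pi.
\]
By Fenchel's theorem every closed curve has total curvature at least $2\pi$. So no component of $\gamma_{\rho_k}$ lies entirely in $Z_k$. Along each component $|(|h_k^\perp|^2)'|\le C|A|$. Hence $h_k^\perp\to0$ uniformly on $\gamma_{\rho_k}$, and \eqref{eqn:frenet} gives
\[
c''+\rho_k^{-2}c\to0\ \text{ in }L^2,\qquad\n-c/\rho_k\to0\ \text{ in }W^{1,2}.
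\]
Fenchel's theorem also bounds the length of each component from below. We may thus assume that the number of components is constant and that $\rho_k\to\rho_*\in[1,2]$. Reparametrize each component with constant speed on $\mathbb S^1$. It then converges in $W^{2,2}$ to a circle $P\cap\pa B_{\rho_*}$ traversed $m\ge1$ times, where $P$ is a plane through $0$. The tangent planes of $h_k$ along it converge uniformly to $P$.

\emph{Step 3: $m=1$.}
Fix $\sigma>0$. Let $\zeta$ be a smooth function on the Grassmannian with values in $[0,1]$. Take $\zeta=1$ near $P$, with support in the planes whose projections are within $\sigma$ of the projection onto $P$. Evaluate $\zeta$ on the tangent planes of $h_k$. The flux of $\zeta h_k^\top/|h_k|^2$ through $\gamma_\rho$ is
\[
F_k(\rho)=\rho^{-2}\int_{\gamma_\rho}\zeta\,|h_k^\top|\,ds.
\]
We have $|\nabla\zeta|\le C_\sigma|A|$ and
\[
\dv\frac{h_k^\top}{|h_k|^2}=\frac{\langle H,h_k\rangle}{|h_k|^2}+\frac{2|h_k^\perp|^2}{|h_k|^4}.
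\]
By \eqref{eqn:annulus} and the divergence theorem, the oscillation of $F_k$ over the regular values in $(1,2)$ tends to zero. Since $F_k(\rho_k)\ge2\pi m-o(1)$, the coarea formula gives
\[
\int_{\Omega_k}\zeta\,da\ge\int_1^2\rho F_k(\rho)\,d\rho\ge3\pi m-o(1).
\]
At points of $\Omega_k\setminus Z_k$ where $\zeta\ne0$, we have $\dist(h_k,P)\le\theta_k+2\sigma$. Let $k\to\infty$ and then $\sigma\to0$. Since $\bC$ is a cone, we get
\[
3\pi m\le\bC\big(P\cap(\overline B_2\setminus B_1)\big)=3\,\bC(P\cap B_1)<6\pi.
\]
Hence $m=1$.

\emph{Step 4: inserting discs.}
For each component there is now a linear isometry $\iota:\R^2\to P$ such that $c\to\rho_*\iota$ in $W^{2,2}(\mathbb S^1)$ and $\n\to\iota$ in $W^{1,2}(\mathbb S^1)$. Let $\mathbb D$ be the unit disc. The trace theorem provides maps $q_k\to\rho_*\iota$ in $W^{5/2,2}(\mathbb D)$ with
\[
q_k=c,\qquad\pa_rq_k=\rho_*\n\qquad\text{on }\pa\mathbb D.
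\]
Since $W^{5/2,2}(\mathbb D)$ embeds in $C^1(\overline{\mathbb D})\cap W^{2,2}(\mathbb D)$, the $q_k$ are immersions with bounded area and $\int|A|^2\to0$.

Discard $\{|h_k|<\rho_k\}$ and attach these discs to $\{|h_k|\ge\rho_k\}$. On the outer side use collar coordinates $z$ in which the distance to the curve is $\rho_*(|z|-1)$. The result is an immersion of a closed surface, of class $C^1\cap W^{2,2}$.

Now scale back by $s_k$. The removed and the inserted parts both have area $O(s_k^2)$. The removed part contains $f_k^{-1}(B_{r_k})$, so it contributes at least $\delta/2$ to $\cE$. The inserted part contributes $o(1)$ to $\cE$ and to $\cW$. Smoothing in $C^1\cap W^{2,2}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the first initial sequence.}
Mollify $f_0$ at scale $1/k$ in finitely many charts, and patch with a partition of unity. The resulting maps $f_k^0$ converge to $f_0$ in $W^{2,2}$ and have bounded gradients. As in Schoen--Uhlenbeck \cite{SU}, we apply the Poincar\'e inequality in dimension two. The mean of $|df_k^0(p)-df_0|^2$ over the disc of radius $1/k$ about $p$ is at most
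\[
C\int_{B_{C/k}(p)}|\nabla^2f_0|^2+o(1),
\]
and this tends to zero uniformly in $p$. Hence $|df_k^0(v)|\ge\frac c2|v|$ for large $k$. The areas and energies therefore converge, and $f_k^0$ is an initial sequence for $\mu_{f_0}$ with levels $(\cE(f_0),\cW(f_0))$.

If $f_0$ is smooth, we use instead the classical solution $f$ on its maximal interval $[0,T_*)$. It satisfies Definition \ref{def:weak} there, together with \eqref{eqn:unif}--\eqref{eqn:holder}. If $T_*<\infty$, then $\mu_{f(t)}$ has a limit as $t\uparrow T_*$. For $t_k\uparrow T_*$, the surfaces $f(t_k)$ form an initial sequence for this limit, with levels $(\cE(f_0)-\cD(T_*),\cW(f_0)-\frac12\cD(T_*))$. We put $T_*$ into $\mathcal T$ and start the construction below at that time. This gives (c).

\emph{Step 2: restarting.}
Let $f_k(t)$ and $\mu_t$ be given by Proposition \ref{prop:limit}, for an initial sequence with levels $(\alpha,\beta)$. Call $t_0\ge0$ \emph{bad} if there are a simple point $x_0$ of $\mu_{t_0}$ and, along a subsequence, $t_k\to t_0$ and $r_k\to0$ with
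\[
\int_{f_k(t_k)^{-1}(B_{r_k}(x_0))}|A|^2da\ge\delta.
\]
By \eqref{eqn:levels} and Lemma \ref{lem:surgery}, at a bad time $\mu_{t_0}$ has an initial sequence with levels
\begin{equation}\label{eqn:drop}
\big(\alpha-\cD(t_0)-\tfrac\delta2,\ \beta-\tfrac12\cD(t_0)\big).
\end{equation}
By \eqref{eqn:holder}, the upper limit of its areas is bounded locally uniformly in $t_0$.

Let $T_1\in[0,\infty]$ be the infimum of the bad times. Suppose that $T_1<\infty$. Since $\mu_t$ and $\cD(t)$ are continuous, a diagonal argument gives an initial sequence for $\mu_{T_1}$ with the levels \eqref{eqn:drop} at $t_0=T_1$. We keep $\mu_t$ on $[0,T_1]$, put $T_1$ into $\mathcal T$, and apply Proposition \ref{prop:limit} again from this new sequence.

The first level is nonnegative and drops by at least $\delta/2$ at each restart. So there are at most $2\cE(f_0)/\delta$ restarts, and the last stage has no bad time. The stages join continuously, so \eqref{eqn:velocity} holds for the whole family. The energy inequalities add up by \eqref{eqn:drop}. We obtain a global weak solution satisfying (a).

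\emph{Step 3: regularity.}
Let $t_0$ be interior to one of the stages, and let $x_0$ be a simple point of $\mu_{t_0}$. Since $t_0$ is not bad, there is $r>0$ such that
\[
\int_{f_k(t)^{-1}(B_{4r}(x_0))}|A|^2da<\delta\qquad\text{for }|t-t_0|<r\text{ and all large }k.
\]
By \eqref{eqn:off}, $f_k$ solves \eqref{eqn:WF} in $B_{2r}(x_0)$ during this time interval. Lemma \ref{lem:KS}(ii) bounds all derivatives of $A$, and hence of the velocity, in $B_r(x_0)$ for $|t-t_0|<r/2$.

Take the graph coordinates of Section \ref{sec:conv} around $x_0$ at time $t_0$. Since the velocity is bounded, these charts cover the preimage of a smaller ball for all $t$ near $t_0$. In each chart, $f_k$ is bounded in every $C^m$ in space and time. It also stays $C^1$-close to its value at $t_0$, so it is an embedding. A subsequence converges smoothly in each chart, and this proves (b).

Finally, let $\cW(f_0)<8\pi$. The Li--Yau inequality for varifolds \cite[Appendix A]{KS04} bounds the density of $\mu_t$ at every point by $\cW(\mu_t)/4\pi<2$. So every point is simple, and at most one of the sheets in (b) passes through it. The support is bounded, because the monotonicity formula gives
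\[
\mu_t(B_1(x))+\int_{B_1(x)}|H|^2d\mu_t\ge c>0\qquad\text{for all }x\in\spt\mu_t.
\]
This proves (d).
\end{proof}

\appendix
\section{Variation formulas for functionals of $f$}\label{app}
Let $\varphi$ be a normal variation of $f$. Then
\begin{gather*}
\pa g_{ij}=-2\langle A_{ij},\varphi\rangle,\qquad\pa(da)=-\langle H,\varphi\rangle\,da,\\
\pa^\perp A_{ij}=\nabla_i\nabla_j\varphi-A_{ik}\langle A_{jk},\varphi\rangle.
\end{gather*}
With $R=\langle A_{ij},A_{ik}\rangle A_{jk}-\frac12|A|^2H$, it follows that
\[
\pa\big(\tfrac12|A|^2da\big)=\big(\langle A_{ij},\nabla_i\nabla_j\varphi\rangle+\langle R,\varphi\rangle\big)da.
\]
In particular $\W=\nabla_i\nabla_jA_{ij}+R$. By the chain rule and Fubini's theorem, the first variation of $\cP_\ve$ at $f$ equals that of $\frac12\int w|A|^2da$, with the function $w=w_f$ of \eqref{eqn:w} held fixed. Hence
\[
\W_\ve=\nabla_i\nabla_j\big((1+w)A_{ij}\big)+(1+w)R+\tfrac12|A|^2(Dw)^\perp.
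\]
The Codazzi equation $\nabla_jA_{ij}=\nabla_iH$ turns this into \eqref{eqn:grad}. Note that $\nabla_i\nabla_jw=D^2w(e_i,e_j)+\langle Dw,A_{ij}\rangle$.

Next let $f^s=f+sX\circ f$. In normal coordinates at a point, and at $s=0$,
\begin{gather*}
\pa_sg_{ij}=\langle DX\,e_i,e_j\rangle+\langle e_i,DX\,e_j\rangle,\qquad\pa_s(da)=\langle e_i,DX\,e_i\rangle\,da,\\
(\pa_sA_{ij})^\perp=\big(D^2X(e_i,e_j)+DX\,A_{ij}\big)^\perp.
\end{gather*}
Therefore
\[
\pa_s\big(\tfrac12|H|^2da\big)=\big(\mathbb T:DX+\langle H,D^2X(e_i,e_i)\rangle\big)da.
\]
By \eqref{eqn:GB}, the derivative of $\cE(f^s)$ at $s=0$ is $L_{\mu_f}(X)$. Since $\cE_\ve$ is invariant under reparametrization, the derivative of $\cE_\ve(f^s)$ at $s=0$ is $\int\langle\W_\ve,X\circ f\rangle\,da$. These two facts give \eqref{eqn:inner}.

\end{document}
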